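\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\ko}{\mathcal O}
\newcommand{\ka}{\mathcal A}
\newcommand{\kf}{\mathcal F}
\newcommand{\kh}{\mathcal H}
\newcommand{\ki}{\mathcal I}
\newcommand{\kj}{\mathcal J}
\newcommand{\ky}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\ch}{ch}

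\begin{document}

\title[]{Period maps along a curve,\\ and the Torelli theorem for hypersurfaces over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global Torelli problem for smooth hypersurfaces is open in almost all degrees and dimensions. We solve its analogue over the function field of a complex curve for hypersurfaces with squarefree discriminant: such a hypersurface is determined by its monodromy representation, up to a constant change of coordinates. The curve is arbitrary, no genericity is assumed, and all degrees $d\geq3$ and dimensions $n\geq1$ are allowed except for plane cubics and cubic surfaces.

The main step shows that two local period maps which agree along the curve have the same image. It combines the Jacobian ring of a nodal hypersurface with the negativity of kernels of Higgs fields.
\end{abstract}

\maketitle

A family of hypersurfaces of degree $d$ in $\PP^{n+1}$ over a smooth connected complex projective curve $B$ is a morphism $\varphi\colon B\to P:=|\ko_{\PP^{n+1}}(d)|$. On the complement of the discriminant $\Delta\subset P$, the primitive cohomology groups $H^n(X,\CC)_{\rm pr}$ form a local system $\VV$. Its pull-back $\varphi^*\VV$ is the basic topological invariant of the family. The Torelli problem over the function field $\CC(B)$ asks whether $\varphi$ can be recovered from it.

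We call $\varphi$ a \emph{Lefschetz family} if it is not constant and $\varphi^*\Delta$ is a reduced divisor, i.e.\ if the discriminant of the family is squarefree. Every non-constant $\varphi$ has this property after composition with a general automorphism of $P$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\geq3$ and $n\geq1$ with $(d,n)\ne(3,1),(3,2)$, and let $\varphi,\varphi'\colon B\to P$ be two Lefschetz families. If $\varphi^*\VV\simeq\varphi'^*\VV$ over a dense Zariski open subset of $B$, then $\varphi'=g\circ\varphi$ for some $g\in\PGL_{n+2}(\CC)$.
\end{thm}

The isomorphism is not required to respect the lattice, the polarization, or the Hodge filtration. Equivalently, one may assume that the generic fibres have isomorphic $\ell$-adic Galois representations. The theorem is false for plane cubics, see Remark \ref{rem:cubic}. It has the following arithmetic consequence.

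\begin{cor}\label{cor:count}
For $(d,n)$ as above, let $\varphi,\varphi'$ be Lefschetz families defined over a number field. Spread them out to smooth families over an arithmetic surface. If the two fibres over each closed point have the same number of rational points, then $\varphi'=g\circ\varphi$ for some $g\in\PGL_{n+2}(\bar\QQ)$.
\end{cor}

Before turning to the proofs, we relate the theorem to what is known and describe the method.

\subsection{Torelli theorems for hypersurfaces}
Plane curves, quartic surfaces, cubic threefolds and cubic fourfolds are determined by their polarized integral Hodge structure. In general, only generic statements are available \cite{Don,CoxGreen,VoisinQ,VoisinS,LZ}.

\begin{thm}[Donagi, Cox--Green, Voisin, Lin--Zhang]\label{thm:generic}
Let $d\geq3$, $n\geq2$ and $(d,n)\neq(3,2)$. The period map for smooth hypersurfaces is generically injective if $d\nmid(n+2)$, if $(d,n)=(5,3)$, or if $d$ is sufficiently large.
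\end{thm}

The remaining cases include cubic sevenfolds and quartic sixfolds, see \cite[Question 1.6]{LZ}. A generic Torelli theorem for one-nodal hypersurfaces, which also excludes $d\mid(n+2)$, is due to Kim and Tenie \cite{KT}.

These results do not apply to a given curve in $P$, which may lie in the locus where the period map fails to be injective. None of them is used below, and the case $d\mid(n+2)$ requires no special treatment.

\subsection{Families over curves}
For abelian schemes, reconstruction from the monodromy goes back to Grothendieck \cite{Groth}. Deligne \cite{Del} showed that, over a fixed base, only finitely many rational local systems of given rank underlie polarized integral variations of Hodge structure. Engel, Lin and Tayou \cite{ELT} proved finiteness for Hodge-generic families of hypersurfaces. For Lefschetz families, Theorem \ref{thm:main} says that each local system occurs at most once.

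Our strategy is to let the isomorphism $\varphi^*\VV\simeq\varphi'^*\VV$ spread from $B$ to the whole moduli space. Deforming an isomorphism together with the hypersurfaces is also a step in the Torelli theorems of Huybrechts and Rennemo \cite{HR} and of Lin and Zhang \cite{LZ}. There the deformation exists for local reasons. In our situation the period image usually has large codimension, and the reason is global. The first non-zero difference between the two period images along $B$ yields a map from an ample bundle to the kernel of a Higgs field, and such a map has to vanish. As a consequence, we obtain an automorphism of the GIT moduli space. A Chern class computation then shows that it comes from a change of coordinates.

\section{Hypersurfaces and their Jacobian rings}
This section fixes the notation and collects three facts, on the centralizer of the infinitesimal variation, on GIT stability, and on the monodromy of a Lefschetz family. Throughout, $(d,n)$ is as in Theorem \ref{thm:main}.

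\subsection{}\label{sec:Griffiths}
Put $N:=n+2$, $S:=\CC[x_0,\ldots,x_{n+1}]$ and $G:=\PGL_N(\CC)$, so that $P=\PP(S_d)$. The irreducible hypersurface $\Delta$ is dual to the Veronese variety, and its equation $\delta$ has degree $\mu=N(d-1)^{N-1}$. Its smooth points are the hypersurfaces whose only singularity is one node $p$. The tangent hyperplane at such a point consists of the forms vanishing at $p$. We set
$$k:=\lceil N/d\rceil,\qquad r:=kd-N,\qquad m:=N-2k,\qquad \sigma:=N(d-2)=2r+md.$$
The assumption on $(d,n)$ implies $m\geq1$.

For $f\notin\Delta$, the Jacobian ring $J=S/(\partial_if)$ is Gorenstein with socle degree $\sigma$. We write $\rho\colon J_\sigma\simeq\CC$ for the Grothendieck residue and $\Omega$ for the standard generator of $\omega_{\PP^{n+1}}(N)$. By \cite{Griff,CG}, the residues of the forms $u\Omega/f^{k+i}$ define an isomorphism
$$\bigoplus_{i=0}^mJ_{r+id}\simeq {\rm Gr}_F H^n(X,\CC)_{\rm pr},$$
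where $J_r$ corresponds to the smallest non-zero step of the Hodge filtration. After rescaling the summands by universal constants, the differential of the period map is multiplication by $J_d=T_fP/T_f(Gf)$. The cup product of complementary summands is $\rho(uv)$, up to non-zero universal constants. As $r+d\leq\sigma$, the action of $J_d$ is faithful. So the local period map has constant rank $\dim J_d$, and its fibres are locally the $G$-orbits.

The next lemma is a form of the maximality theorem of Carlson and Donagi \cite{CD}. We include a proof of the version we need.

\begin{lem}\label{lem:max}
Assume $m\geq2$. Any endomorphism $\xi$ of degree $d$ of $\bigoplus_iJ_{r+id}$ that commutes with $J_d$ is multiplication by an element of $J_d$.
\end{lem}

\begin{proof}
The module is generated by $J_r$, so it suffices to treat the restriction $\xi\colon S_r\to J_{r+d}$. For $r=0$ there is nothing to show. Otherwise, let $u\in S_{r-1}$. The element $x_i\xi(x_ju)-x_j\xi(x_iu)$ is annihilated by $S_{d-1}$, and hence vanishes because $r+2d\leq\sigma$. Thus $\xi$ extends to an $S$-linear map $\fm^r\to J$ of degree $d$, where $\fm=(x_0,\ldots,x_{n+1})$.

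The obstruction to extending it to $S$ lies in $\Ext^1_S(S/\fm^r,J)_d$. By the Koszul resolutions, $\Ext^1_S(\CC,J)\simeq{\rm Tor}^S_{N-1}(\CC,J)(N)$ is concentrated in degree $\sigma-d+1$. The module $S/\fm^r$ is filtered by copies of $\CC(-j)$ with $0\leq j<r$, and $d+j<\sigma-d+1$ for these $j$. So the obstruction group is zero.
\end{proof}

\subsection{}
Let $q\colon P^{\rm ss}\to M$ be the GIT quotient and let $M^{\rm s}=q(P^{\rm s})$ be its stable part.

\begin{lem}\label{lem:stable}
Hypersurfaces with at most $A_1$ and $A_2$ singularities are stable. Both $P\setminus P^{\rm s}$ and $M\setminus M^{\rm s}$ have codimension at least three.
\end{lem}

\begin{proof}
By a theorem of Park \cite[Thm.\ A]{Park}, a hypersurface of degree $d\geq 3$ is stable if its minimal exponent exceeds $N/d$. For the singularities in question, this exponent is at least $n/2+1/3$, which exceeds $N/d$ in our range.

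Forms of degree $d$ generate the $3$-jets at each point of $\PP^{n+1}$. Being singular at a given point imposes $N$ conditions, and being worse than $A_2$ imposes two more. This proves the claim for $P$. The claim for $M$ follows, since all fibres of $q$ have dimension at least $\dim G$.
\end{proof}

\subsection{}
The vanishing cycles are conjugate up to sign and span the fibre of $\VV$. Therefore, $\VV$ is irreducible and has non-trivial monodromy around $\Delta$, see \cite[Ch.\ 3]{VoisinBook}. This local monodromy is unipotent for $n$ odd and a reflection for $n$ even.

\begin{lem}\label{lem:mono}
For a Lefschetz family, $\varphi^*\VV$ is irreducible. In the situation of Theorem \ref{thm:main}, one has $\varphi^*\Delta=\varphi'^*\Delta$, and the given isomorphism preserves the Hodge filtration and, up to a scalar, the intersection form.
\end{lem}

\begin{proof}
Let $H^\circ\subset H:=\PGL(S_d)$ be the open set of all $h$ for which $h\varphi$ is a Lefschetz family. Then $Z:=\{(h,b)\in H^\circ\times B\mid h\varphi(b)\notin\Delta\}$ is a topological fibre bundle over $H^\circ$ with fibre $B\setminus\varphi^{-1}\Delta$. It is also Zariski open in the analogous subset of $H\times B$, which is a fibre bundle over $P\setminus\Delta$ with connected fibres. Hence $\pi_1(Z)\to\pi_1(P\setminus\Delta)$ is onto, and the image of $\pi_1(B\setminus\varphi^{-1}\Delta)$ is a normal subgroup. It contains a meridian of $\Delta$, so it is the whole group. This proves the first assertion.

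The divisor $\varphi^*\Delta$ is the set of points with non-trivial local monodromy, and so it equals $\varphi'^*\Delta$. By Schur's lemma, the invariant bilinear form is unique up to scaling and $\Hom(\varphi^*\VV,\varphi'^*\VV)$ is one-dimensional. By the theorem of the fixed part \cite{Schmid}, this space is a sub-Hodge structure of weight zero in each fibre. It is therefore of type $(0,0)$.
\end{proof}

\section{The period map at a node}
We fix a Lefschetz family $\varphi$ and write $\Sigma:=\varphi^*\Delta$. The aim of this section is an infinitesimal Torelli theorem at the points of $\Sigma$ that includes the direction transversal to $\Delta$. For a related result on nodal hypersurfaces see \cite[Prop.\ 6.1]{KT}.

\subsection{}\label{sec:setup}
For $n$ odd let $C:=B$. For $n$ even, $\mu$ and hence $\deg\Sigma$ are even, and we let $C\to B$ be a double cover branched along $\Sigma$. We keep the notation $\varphi$ and $\Sigma$ on $C$. The local monodromies of $\varphi^*\VV$ on $C$ are unipotent. Let $\kh$ be its canonical extension, with the extended Hodge filtration $F^\bullet$, and put
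$$\fg:=\End(\kh),\qquad \fg^i:={\rm Gr}_F^i\,\fg.$$

For $b\in\Sigma$, choose a local coordinate $z$ on $B$ and extend it to coordinates $(z,w)$ on $P$ with $\Delta=\{z=0\}$ and $\varphi(z)=(z,0)$. By the nilpotent orbit theorem \cite{Schmid}, the local period map has the form
\begin{equation}\label{eqn:orbit}
\exp(\nu\log z)\,\Psi(z,w)\quad(n\text{ odd}),\qquad \Psi(y,w)\ \text{ with } y^2=z\quad(n\text{ even}).
\end{equation}
Here $\nu$ is nilpotent and $\Psi$ is a holomorphic map to the flag variety.

Set $\partial:=z\partial_z$ for $n$ odd and $\partial:=\partial_y$ for $n$ even. Let $E$ be the vector bundle on $C$ that equals $\varphi^*T_P$ away from $\Sigma$ and is spanned by $\partial$ and the $\partial_{w_i}$ near $\Sigma$. Similarly, let $L$ be the line bundle that equals $T_C$ away from $\Sigma$ and is spanned by $\partial$ near $\Sigma$. By (\ref{eqn:orbit}), the differential of the period map extends to a homomorphism $E\to\fg^{-1}$. Its composition with $L\to E$ is the Higgs field $\theta\colon L\to\fg^{-1}$ of the variation on $C$.

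Let $\kf\subset\kh$ be the smallest non-zero Hodge bundle.

\begin{lem}\label{lem:top}
The residues $\omega_u={\rm Res}(u\Omega/f^k)$, $u\in S_r$, define a generically surjective homomorphism $S_r\otimes\varphi^*\ko(k)\to\kf$ on all of $C$.
\end{lem}

\begin{proof}
We have to show that $\omega_u$ has no pole along $\Delta$ with respect to the canonical extension. For this it suffices that its periods grow at most logarithmically on a general pencil $f_0-zf_1$ with $f_0$ nodal.

Put $h=f_0/f_1$ and $\eta=u\Omega/f_1^k$. Primitive cohomology injects into the cohomology of the affine part $f_1\neq0$, and there $(k-1)!\,\omega_u=\nabla_{\partial_z}^{k-1}(\eta/dh)$. The function $h$ has a non-degenerate critical point in $n+1$ variables. So the periods of $\eta/dh$ have the form
$$a_0(z)+z^{(n-1)/2}\bigl(a_1(z)+a_2(z)\log z\bigr)$$
with $a_i$ holomorphic, see \cite[Ch.\ 10, 11]{AGV}. Now use $k-1\leq(n-1)/2$, which is equivalent to $m\geq1$.
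\end{proof}

\subsection{}
We can now prove the infinitesimal Torelli theorem along $C$.

\begin{prop}\label{prop:inf}
The image $T$ of $E\to\fg^{-1}$ is a subbundle of rank $\dim J_d$.
\end{prop}

\begin{proof}
Only the points $b\in\Sigma$ need an argument. Let $R\subset R'$ be the local rings of $B$ and $C$ at $b$. Let $f\in R[x_0,\ldots,x_{n+1}]$ be an equation of the family, with node $p=[1:0:\cdots:0]$ in the special fibre. Put
$$\kj:=R[x_0,\ldots,x_{n+1}]/(\partial_if),\qquad\fq:=(z,x_1,\ldots,x_{n+1}),\qquad\ki:=\fq\kj.$$
The special fibre has finite stabilizer, so $\kj_d$ is free. By the description of the tangent space of $\Delta$, the image of $E$ in $\kj_d\otimes R'$ is $\ki_d$ for $n$ odd and $R'\ki_d+yR'\kj_d$ for $n$ even. In both cases it has colength one.

Let $\Lambda$ be the module of all elements of $\kj_d\otimes{\rm Frac}(R')$ that act on ${\rm Gr}_F\kh$ without pole. It contains the image of $E$, and we have to show equality. So it is enough to prove
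\begin{equation}\label{eqn:Lambda}
\Lambda\subsetneq\kj_d\otimes R'.
\end{equation}
We use three observations.

(i) For $g_1,\ldots,g_m\in\Lambda$ one has $\rho(S_{2r}\,g_1\cdots g_m)\subset R'$. Indeed, up to a constant, $\rho(uvg_1\cdots g_m)$ is the cup product of $g_1\cdots g_m\,\omega_u$ with $\omega_v$, and Lemma \ref{lem:top} applies.

(ii) The residue pairing identifies $\ki_{\sigma-a}$ with $\Hom_R(\kj_a,R)$ for all $a$. This is the classical duality for inertia forms, cf.\ \cite{Jou}, and can be seen as follows. Since $p$ is a node and $\varphi$ is transversal to $\Delta$, the $\partial_if$ cut out the reduced point $p$ in $\PP^{n+1}_R$. Hence they form a regular sequence, and $\ki$ is the local cohomology $H^0_\fm(\kj)$. The self-duality of the Koszul resolution of $\kj$ gives $R\Gamma_\fm(\kj)\simeq R\Hom_R(\kj,R)(-\sigma)$, where the dual is taken degreewise. On the generic fibre this is the residue pairing. Now take $H^0$.

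(iii) The $R$-span of $S_{2r}\,\ki_d^{\,m-1}$ contains $\ki_{\sigma-d}$. For $m=1$ this is clear. For $m\geq2$, the products $S_{2r}\,\fq_d^{\,m-1}$ span the part of $\fq^{m-1}$ of degree $\sigma-d=2r+(m-1)d$, as one checks on monomials. Set $x_0=1$. The $\partial_if$ generate $\fq$ locally at $p$. So any element of $\fq$ is congruent modulo $\fq^{m-1}$ to a sum $\sum c_i\partial_if$ with $c_i$ of degree at most $m-3$ in $x$. As $(m-3)+(d-1)\leq\sigma-d$, the claim follows.

By (i) and (iii), every element of $\Lambda$ pairs integrally with $\ki_{\sigma-d}$. By (ii), this module is the dual of the free module $\kj_d$. Hence $\Lambda\subset\kj_d\otimes R'$. If equality held, then (i) would give $\rho(\kj_\sigma)\subset R$, and (ii) with $a=\sigma-d$ would give $\kj_d=\ki_d$. This is absurd, which proves (\ref{eqn:Lambda}).
\end{proof}

\begin{cor}\label{cor:ample}
Let $Q$ be the quotient of $T$ by the saturation of $\theta(L)$. Then $Q$ is ample.
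\end{cor}

\begin{proof}
By construction, $\Coker(L\to E)$ is the pull-back of $\Coker(T_B\to\varphi^*T_P)$. So $Q$ is a quotient of the ample bundle $\varphi^*T_P$.
\end{proof}

\section{Comparing period images}
The local period images at the points $\varphi(b)$ fit into a family over the complete curve $C$. We construct this family and then show that it depends only on the local system.

\subsection{}
Let ${\rm Fl}\to C$ be the bundle of flags in $\kh$ of the same type as $F^\bullet$, and let $s$ be the section given by $F^\bullet$. The normal bundle of $s$ is $\fg/F^0\fg$, which contains $\fg^{-1}$. For $b\notin\Sigma$, parallel transport to $\varphi(b)$ defines a local period map $(P,\varphi(b))\to{\rm Fl}_b$. Its image is a germ of a submanifold $Y_b$.

\begin{lem}\label{lem:Y}
There is a germ of a submanifold $\ky\subset{\rm Fl}$ along $s(C)$, smooth over $C$, whose fibre at $s(b)$ is $Y_b$ for all $b\notin\Sigma$. The normal bundle of $s(C)$ in $\ky$ is $T$.
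\end{lem}

\begin{proof}
This is clear away from $\Sigma$. Near a point of $\Sigma$, trivialize $\kh$ as in (\ref{eqn:orbit}). The period map centred at $(z,0)$, respectively $(y,0)$, then reads
\begin{equation}\label{eqn:centred}
\Phi(z;a,w)=\exp(a\nu)\Psi(ze^a,w),\qquad\text{respectively}\qquad \Phi(y;a,w)=\Psi(y+a,w).
\end{equation}
These maps are holomorphic near the origin. Their rank in the variables $(a,w)$ is $\dim J_d$ on a dense open set, and also at the origin by Proposition \ref{prop:inf}. So the rank is constant, and we take $\ky$ to be the image.
\end{proof}

\subsection{}
We shall use the negativity of kernels of Higgs fields, see \cite{Zuo} or \cite[Lem.\ 1.2]{VZ}. It concerns a polarized variation with unipotent local monodromies on a punctured projective curve, and says that a subbundle of an extended Hodge bundle ${\rm Gr}^i_F$ annihilated by the Higgs field has degree at most zero. Applied to $\End(\varphi^*\VV)$, it gives

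\begin{lem}\label{lem:neg}
A homomorphism from an ample vector bundle on $C$ to $\fg^i$ whose image commutes with $\theta$ is zero.\qed
\end{lem}

Now let $\varphi,\varphi'$ be as in Theorem \ref{thm:main}. By Lemma \ref{lem:mono}, we may identify their $\Sigma$, $C$, $\kh$, $F^\bullet$ and $\theta$. We write $T'$, $Q'$, $\ky'$, etc.\ for the remaining objects attached to $\varphi'$. Recall that in characteristic zero, tensor products and symmetric powers of ample bundles are ample.

\begin{prop}\label{prop:equal}
One has $\ky=\ky'$.
\end{prop}

\begin{proof}
Suppose not. As the dimensions agree, the ideal of $\ky'$ restricts to a non-zero ideal on $\ky$. Let $e\geq1$ be its order of vanishing along $s(C)$. The leading terms define a non-zero homomorphism
$$\tau\colon\Sym^eT\to(\fg/F^0\fg)/T'.$$
In a flat trivialization over a small disc $D$ disjoint from $\Sigma$, one has $\ky=D\times Y$ and $\ky'=D\times Y'$, and $s$ traces a curve in $Y$ with tangent $\theta$. The equations of $Y'$ vanish on $Y$ to order at least $e$ at every point of this curve. Differentiating their derivatives of order $e-1$ along the curve gives $\tau(\theta,\,\cdot\,,\ldots,\,\cdot\,)=0$. Hence $\tau$ factors through the ample bundle $\Sym^eQ$.

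(i) Assume $m\geq2$. Both $T$ and $T'$ are abelian and contain $\theta$. So the commutator defines a map $Q\otimes Q'\to\fg^{-2}$, and its image commutes with $\theta$ by the Jacobi identity. It vanishes by Lemma \ref{lem:neg}, and Lemma \ref{lem:max} yields $T=T'$. In other words, $e\geq2$.

Next we compute at a point $b\notin\Sigma$. The Hodge decomposition identifies $\mathfrak n:=\bigoplus_{i<0}\fg_b^i$ with a nilpotent subalgebra of $\End(\kh_b)$, and $\exp(\mathfrak n)$ with an open neighbourhood of $s(b)$ in ${\rm Fl}_b$. A map $g$ to $\exp(\mathfrak n)$ satisfies Griffiths transversality if and only if $g^{-1}dg$ has values in $\fg_b^{-1}$. A linear projection $\mathfrak n\to T_b$ provides coordinates $x\in T_b$ on both $Y_b$ and $Y'_b$. The resulting parametrizations are related by
$$g(x)=g'(x)\exp\bigl(t_e(x)+t_{e+1}(x)+\cdots\bigr),$$
where $t_j\colon T_b\to\mathfrak n$ is homogeneous of degree $j$ and $t_e$ represents $\tau_b$. We have $g'^{-1}dg'=dx+O(|x|)$ and $2e-1\geq e+1$. Therefore,
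$$g^{-1}dg=g'^{-1}dg'+dt_e+\bigl([dx,t_e]+dt_{e+1}\bigr)+O(|x|^{e+1}).$$
The terms of order $e-1$ show that $t_e$ has values in $\fg_b^{-1}$. The $\fg_b^{-2}$-component of the terms of order $e$ then shows that the one-form $[dx,t_e]$ is exact.

Thus $\tau$ has values in $\fg^{-1}/T$, and
$$c(v_0,\ldots,v_e):=[v_0,\tau(v_1,\ldots,v_e)]$$
is symmetric in $v_0,\ldots,v_e\in T$. It is well defined on all of $C$, because $T$ is abelian. By symmetry, $c$ factors through $\Sym^{e+1}Q$. In particular, the values of $\tau$ commute with $\theta$, and by the Jacobi identity so do those of $c$. Lemma \ref{lem:neg} gives $c=0$, and then Lemma \ref{lem:max} gives $\tau=0$, a contradiction.

(ii) Assume $m=1$. By Lemma \ref{lem:mono}, $\ky$ and $\ky'$ lie in the same bundle of Lagrangian Grassmannians. So $\tau$ has values in $\Sym^2\kf^\vee/T'$, which is the dual of
$$W:={\rm Ker}(\Sym^2\kf\to T'^\vee).$$
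Write $\ko(1)$ for $\varphi'^*\ko(1)$. Let $W_1\subset\Sym^2S_r\otimes\ko(2k)$ be the preimage, under multiplication, of the image of
$$(\partial_if')\colon S_{2r-d+1}^{\oplus N}\otimes\ko(2k-1)\to S_{2r}\otimes\ko(2k).$$
Then $W_1$ is an extension of a quotient of a sum of copies of $\ko(2k-1)$ by a sum of copies of $\ko(2k)$, so it is ample or zero. As $J_{2r}$ is dual to $J_d$, Lemma \ref{lem:top} and the cup product formula in Section \ref{sec:Griffiths} give a generically surjective map $W_1\to W$. But $\Sym^eQ\otimes W_1$ has no non-zero map to $\ko_C$. Hence again $\tau=0$.
\end{proof}

\section{Algebraization}
Proposition \ref{prop:equal} matches the hypersurfaces near $\varphi(B)$ with those near $\varphi'(B)$, up to the action of $G$. We show that this correspondence is algebraic and then that it is linear.

\subsection{}
The first step is to write the correspondence down, including at the nodal fibres.

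\begin{lem}\label{lem:Gamma}
There are germs of submanifolds $\Gamma_b\subset P\times P$ at $(\varphi(b),\varphi'(b))$, $b\in B$, with the following properties.

{\rm (i)} For $t$ near $b$, the point $(\varphi(t),\varphi'(t))$ lies on $\Gamma_b$, and the germ of $\Gamma_b$ at this point is $\Gamma_t$.

{\rm (ii)} Both projections $\Gamma_b\to P$ are submersions whose fibres are open subsets of $G$-orbits.

{\rm (iii)} The pull-backs of the divisor $\Delta$ under the two projections coincide.
\end{lem}

\begin{proof}
For $b\notin\Sigma$, take the fibre product of the two local period maps over $Y_b=Y_b'$.

Let $b\in\Sigma$. The orbit of $\varphi(b)$ lies in $\Delta$, so the local branch of $\varphi(B)$ is contained in a slice $K$ complementary to this orbit. Choose $K'$ in the same way, and use coordinates $(z,w)$ as before, now on the slices. It suffices to find an isomorphism $\chi\colon K\simeq K'$ that commutes with the period maps and satisfies $\chi\varphi=\varphi'$ and $\chi^*\Delta=\Delta$. One then takes for $\Gamma_b$ the set of all $(gx,g'\chi(x))$ with $x\in K$ and $g,g'\in G$ close to the identity.

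On the slices, the maps (\ref{eqn:centred}) parametrize $\ky=\ky'$ isomorphically. For $n$ even, $\Psi$ and $\Psi'$ therefore embed the double covers of $K$ and $K'$ with the same image, and they agree for $w=0$. Both turn the covering involution into the same reflection. So $\Psi'^{-1}\Psi$ descends to the required $\chi$.

For $n$ odd, there are unique holomorphic functions $a'(z,w)$ and $w'(z,w)$ with $\Phi(z;0,w)=\Phi'(z;a',w')$, and they vanish for $w=0$. Set $\chi(z,w):=(ze^{a'},w')$. By (\ref{eqn:orbit}), it commutes with the period maps. The map obtained by exchanging $\varphi$ and $\varphi'$ is its inverse, because off $\Delta$ the period map is an immersion on the slices.
\end{proof}

Write $M={\rm Proj}(A)$, where $A_j:=H^0(P,\ko(j\mu))^{{\rm SL}_N}$, so that $\delta\in A_1$. The next proof is the standard argument for extending functions from a neighbourhood of a curve in projective space, cf.\ \cite{Hart,HM}.

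\begin{prop}\label{prop:psi}
There is a graded automorphism $\psi^*$ of $A$ with $\psi^*\delta=\delta$, such that the induced automorphism $\psi$ of $M$ satisfies $q(f')=\psi(q(f))$ for all $(f,f')\in\Gamma_b$ and all $b\in B$.
\end{prop}

\begin{proof}
Let $a\in A_j$. By (ii) and (iii), the expression $a(f')\,(\delta(f)/\delta(f'))^j$ is holomorphic on $\Gamma_b$ and constant along the fibres of the first projection. So it defines a germ $a_b$ of a section of $\ko(j\mu)$ at $\varphi(b)$, which we view as a homogeneous function on $S_d$. By (i), the germs $a_b$ are analytic continuations of each other along $B$.

A partial derivative of order $e>j\mu$ of these germs defines a global section of the negative line bundle $\varphi^*\ko(j\mu-e)$, and this section is zero. Hence the Taylor series of $a_b$ terminates. So $a_b$ is a polynomial $\psi^*a$ of degree $j\mu$, independent of $b$. It is invariant by (ii). Clearly, $\psi^*$ is a ring homomorphism fixing $\delta$, and exchanging $\varphi$ and $\varphi'$ produces its inverse.
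\end{proof}

\subsection{}
We now try to lift $\psi$ to $P$. By Lemma \ref{lem:stable}, the open set $P_1:=P^{\rm s}\cap(\psi q)^{-1}(M^{\rm s})$ contains $\varphi(B)$, and its complement has codimension at least three. Consider
$$\{(f,f')\in P_1\times P^{\rm s}\mid q(f')=\psi(q(f))\}.$$
Its projection to $P_1$ is open and its fibres are $G$-orbits. So it is irreducible of dimension $\dim P+\dim G$. Let $\Gamma$ be its normalization, on which $G\times G$ acts. The geometric quotient of $\Gamma$ by the second factor is finite and birational over $P_1$, and hence equals $P_1$. For every non-zero homogeneous $a\in A$, one has
\begin{equation}\label{eqn:div}
{\rm div}\,a(f')={\rm div}\,(\psi^*a)(f)\quad\text{on }\Gamma,
\end{equation}
because a power of $a$ defines a Cartier divisor on $M$.

Each $\Gamma_b$ is a smooth analytic branch of the variety above, so it is the germ of $\Gamma$ at a smooth point $\gamma(b)$. By Lemma \ref{lem:Gamma} (i), this defines a morphism $\gamma\colon B\to\Gamma$ that lifts $(\varphi,\varphi')$.

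The stabilizer of $\gamma(b)$ in the second factor is trivial. Indeed, it is a finite group acting on $\Gamma_b$ over $P$, so its fixed locus maps submersively to $P$. Hence it fixes hypersurfaces $f'$ for which $q(f')$ is general. But a general hypersurface has no non-trivial linear automorphism \cite{MM,Poonen}.

Let $P_0\subset P_1$ be the open set over which the second factor acts freely and the second projection $\Gamma\to P$ is smooth. Then $\Gamma$ is a $G$-torsor over $P_0$. We have just seen that $\varphi(B)\subset P_0$. Since every divisor in $P$ meets $\varphi(B)$, the complement of $P_0$ has codimension at least two. Let $\ka$ be the bundle of matrix algebras associated with the torsor, extended to a reflexive sheaf on $P$. Then $c_1(\ka)=0$, and $\gamma$ trivializes $\varphi^*\ka$.

\begin{lem}\label{lem:ss}
The sheaf $\ka$ is slope semistable.
\end{lem}

\begin{proof}
Otherwise, there is a non-zero section of $(\bigwedge^j\ka)(-a)$ on $P_0$ for some $j$ and some $a>0$. Let $e\geq0$ be the minimum of its vanishing orders at the points of $\varphi(B)$. Its Taylor coefficients of order $e$ form a non-zero section of
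$$\varphi^*\bigl(\Sym^e\Omega_P\otimes({\textstyle\bigwedge^j}\ka)(-a)\bigr).$$
This is impossible, for the bundle embeds into a sum of copies of $\varphi^*\ko(-e-a)$.
\end{proof}

\begin{lem}\label{lem:ch}
One has $\ch_2(\ka)=0$.
\end{lem}

\begin{proof}
Let $\Pi\subset P$ be a general plane. Then $\Pi\subset P_1$, the set $\Pi\setminus P_0$ is finite, and $\ka$ is locally free along $\Pi$. By purity, the Brauer group of $\Pi\cap P_0$ is trivial. So the torsor comes from a vector bundle $V$ of rank $N$, which extends to $\Pi$, and $\ka|_\Pi\simeq\End(V)$. The second projection of $\Gamma$ defines a section $f'$ of $(\Sym^dV)(e)$ for some $e$, which also extends to $\Pi$.

The equality (\ref{eqn:div}) holds on $\Pi$, as it holds off a finite set. Therefore, at every point $f\in\Pi$, the form $f'$ is semistable and has image $\psi(q(f))\in M^{\rm s}$. So it is stable. It follows that the infinitesimal actions
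$$\mathfrak{gl}_N\otimes\ko_\Pi\to S_d\otimes\ko_\Pi(1)\qquad\text{and}\qquad\End(V)\to(\Sym^dV)(e)$$
are injective with locally free cokernels. Over $\Pi\cap P_0$, both cokernels are obtained by descent from the quotient of $T_\Gamma$ by the Lie algebra of $G\times G$. So they are isomorphic there, and hence on $\Pi$.

Write the Chern roots of $V$ as $v_i+c_1(V)/N$ and put $\kappa:=\frac12\sum v_i^2$. Let $h$ be the class of a line and $h':=eh+d\,c_1(V)/N$. Comparing the Chern characters of the two cokernels gives
$$\dim(S_d)\exp(h)-N^2=\Bigl(\dim(S_d)+\binom{N+d}{N+1}\kappa\Bigr)\exp(h')-(N^2+2N\kappa).$$
In degree one this says $h'=h$. In degree two it then says $\kappa=0$, because $\binom{N+d}{N+1}>2N$. Thus $\ch_2(\ka|_\Pi)=2N\kappa=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By \cite[Thm.\ 2]{Simpson}, a slope semistable reflexive sheaf with $\ch_1=\ch_2=0$ on a projective manifold is a successive extension of stable bundles with vanishing Chern classes. Such stable bundles are flat. As $P$ is simply connected and $H^1(P,\ko)=0$, Lemmas \ref{lem:ss} and \ref{lem:ch} show that $\ka$ is a trivial vector bundle. Its multiplication is then constant, so $\ka$ is the trivial bundle of matrix algebras and the torsor $\Gamma|_{P_0}$ has a section.

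This section gives a morphism $\lambda\colon P_0\to P$, and $\lambda^*\Delta=\Delta$ by (\ref{eqn:div}). Hence $\lambda^*\ko(1)\simeq\ko(1)$, i.e.\ $\lambda$ is induced by a linear endomorphism of $S_d$, and $\delta\circ\lambda$ is a non-zero multiple of $\delta$. The Veronese variety spans its ambient space, so $\Delta$ is not a cone, and therefore $\lambda$ is invertible. By biduality, the transpose of $\lambda$ preserves the Veronese variety. Thus $\lambda\in G$.

Finally, $\gamma$ and the pull-back of the above section are two sections of the $G$-torsor $\varphi^*\Gamma$. They differ by a morphism $B\to G$, which is constant because $B$ is complete and $G$ is affine. So $\varphi'=g\circ\lambda\circ\varphi$ for some $g\in G$.\qed

\subsection{Proof of Corollary \ref{cor:count}}
The non-primitive cohomology contributes equally to the two point counts. By the trace formula and Chebotarev's theorem, the primitive $\ell$-adic local systems of the two families have the same character. They are geometrically irreducible by Lemma \ref{lem:mono}, and so they are isomorphic. After base change to $\CC$ and the choice of an embedding $\QQ_\ell\subset\CC$, Theorem \ref{thm:main} applies. The elements $g$ with $\varphi'=g\circ\varphi$ thus form a non-empty variety over the number field, and this variety has a point over $\bar\QQ$.\qed

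\section{Further comments}
We end with the limits of Theorem \ref{thm:main}.

\begin{remark}\label{rem:cubic}
Consider a general pencil of plane cubics and its transform under the quadratic Cremona transformation centred at three base points. They define the same elliptic surface, and hence the same local system. With the usual notation, the two plane models are given by the classes $h$ and $h'=2h-e_1-e_2-e_3$. Neither $h+h'$ nor $h-h'$ is divisible by three modulo the fibre class. So no automorphism of the generic fibre maps $h$ to $h'$, and the two pencils are not related by an element of $G$. Our proof breaks down here because a general plane cubic has non-trivial linear automorphisms.

For cubic surfaces the period map is constant, and the method gives no information.
\end{remark}

\begin{remark}
The assumption on the discriminant enters in Lemma \ref{lem:mono}, in Proposition \ref{prop:inf}, and in the ampleness of $Q$ and $Q'$. We use it for both families. If only $\varphi$ is a Lefschetz family, then $\varphi'$ could have bad fibres that the monodromy does not detect, and we have no control over the positivity of $Q'$. For this reason, Theorem \ref{thm:main} does not settle the cases left open by Theorem \ref{thm:generic}, nor the global Torelli problem over $\CC$.
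\end{remark}

\end{document}
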